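\documentclass[reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{deflem}[theorem]{Definition and Lemma}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\Zh}{\widehat{\mathbf Z}'}
\newcommand{\A}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\D}{\mathrm D}
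\newcommand{\DM}{\mathrm{DM}}
\newcommand{\RG}{\mathrm R\Gamma_{\mathrm c}}
\newcommand{\Hc}{H_{\mathrm c}}
\newcommand{\red}{\mathrm r}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Integral Forms of Deligne--Lusztig Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $\ell$-adic cohomology complexes of a classical or affine Deligne--Lusztig variety in characteristic $p$ arise, for all $\ell\ne p$, from a single complex of representations over $\mathcal O_K[1/p]$, where $K=\Q(\sqrt{-p})$. A number field can replace $K$ exactly when it splits the quaternion algebra ramified at $p$ and $\infty$. In particular, each cohomology group of an affine Deligne--Lusztig variety is independent of $\ell$ as a smooth representation, and is torsion-free for almost all $\ell$.
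\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The cohomology of Deligne--Lusztig varieties is the main source of representations of finite reductive groups. Affine Deligne--Lusztig varieties describe special fibres of moduli spaces of $p$-divisible groups and of local shtukas, and their cohomology provides representations of $p$-adic groups.

Both constructions require an auxiliary prime $\ell\neq p$. For a general variety in characteristic $p$ it is an open problem whether the Betti numbers are independent of $\ell$, see \cite{Ill}, and whether the $\Z_\ell$-cohomology is torsion-free for almost all $\ell$. To our knowledge, both questions have been open for affine Deligne--Lusztig varieties. Here trace formulas are of limited use. They only see alternating sums, and the cohomology groups need be neither semisimple nor admissible.

Over the complex numbers such questions are settled by singular cohomology: all $\ell$-adic complexes come from one complex over $\Z$. Serre observed that supersingular curves rule out such a theory in characteristic $p$. We prove that for classical and affine Deligne--Lusztig varieties, Serre's obstruction is the only one.

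\subsection{Integral forms}
Let $k=\overline{\mathbf F}_p$. We consider two kinds of $k$-schemes $X$ with an action of a group $J$.
\begin{enumerate}
\item[(C)] \emph{Classical case.} Let $\bG$ be a connected reductive group over $\mathbf F_q$ with Frobenius $F$. Let $\bV$ be the unipotent radical of a parabolic subgroup with $F$-stable Levi factor $\bL$. Then $J=\bG^F\times\bL^F$, and $X$ is
\[
Y_\bV=\{g\bV\mid g^{-1}F(g)\in \bV F(\bV)\}\qquad\text{or}\qquad Y_\bV/\bL^F.
\]
\item[(A)] \emph{Affine case.} Let $G$ be a quasi-split connected reductive group over a non-archimedean local field $\mathsf F$ of residue characteristic $p$. Let $\sigma$ be the Frobenius of $\breve{\mathsf F}$, let $b\in G(\breve{\mathsf F})$, and let $\mathcal K\subset G(\breve{\mathsf F})$ be a $\sigma$-stable parahoric subgroup. For a locally closed finite union $\Sigma$ of $\mathcal K$-double cosets, we take
\[
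X=X_\Sigma(b)=\{g\mathcal K\mid g^{-1}b\sigma(g)\in\Sigma\},\qquad J=\{g\mid g^{-1}b\sigma(g)=b\}.
\]
\end{enumerate}
We write $\D(J,R)$ for the derived category of smooth $R[J]$-modules. Let $K$ be a number field and $\Lambda=\mathcal O_K[1/p]$. A \emph{$\Lambda$-form} of the cohomology of $X$ is a complex $C\in\D(J,\Lambda)$ whose total cohomology is a finitely generated $\Lambda[J]$-module, together with isomorphisms
\[
C\otimes_\Z\Z_\ell\cong\RG(X,\Z_\ell)\otimes_\Z\Lambda\quad\text{in }\D(J,\Lambda\otimes_\Z\Z_\ell),\qquad\text{for all }\ell\neq p.
\]
Let $B_{p,\infty}$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$. A number field splits $B_{p,\infty}$ if and only if it is totally imaginary and all its local degrees at $p$ are even. An example is $\Q(\sqrt{-p})$.

\begin{theorem}[Theorem \ref{classical}, Proposition \ref{sharp}, Theorem \ref{affine}]\label{main}
The following are equivalent:
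\begin{enumerate}
\item The field $K$ splits $B_{p,\infty}$.
\item For every $(X,J)$ as in {\rm(C)} or {\rm(A)}, the cohomology of $X$ has a $\Lambda$-form.
\end{enumerate}
\end{theorem}

Thus one coefficient ring serves all groups in characteristic $p$. In the affine case, this answers the two questions above.

\begin{corollary}\label{maincor}
Let $(X,J)$ be as in {\rm(A)}.
\begin{enumerate}
\item For each $i$, the isomorphism class of the smooth representation $\Hc^i(X,\Q_\ell)\otimes_\iota\mathbf C$ of $J$ depends neither on $\ell\ne p$ nor on the embedding $\iota\colon\Q_\ell\to\mathbf C$.
\item There is an integer $N\geq1$ which kills the torsion of $\Hc^*(X,\Z_\ell)$ for all $\ell\neq p$.
\end{enumerate}
\end{corollary}

\subsection{Twisted Tate motives}
Rational Tate motives over $k$ are the same as graded complexes of $\Q$-vector spaces, so their realizations have an evident rational structure. The motives of Deligne--Lusztig varieties are not Tate in general. However, the failure is measured by one invertible motive for each representation.

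\begin{theorem}[Theorem \ref{lines}]
For every irreducible representation $\rho$ of $\bG^F$ there is an invertible Chow motive $L_\rho$ with the following property. Whenever $\bL$ is a torus, the $\rho$-isotypic part of the motive of $Y_\bV$ is the tensor product of $L_\rho$ and a Tate motive.
\end{theorem}

The motive $L_\rho$ is constant on Harish-Chandra series, up to twists and shifts. This allows us to divide by it on a whole direct factor of the category of representations of a $p$-adic group. A computation of Hasse invariants brings the coefficients down to $K$. We then glue the resulting rational complex to the \'etale complexes.

\subsection{Comparison with earlier results}
In case (C), the alternating sum of the cohomology groups is independent of $\ell$ by Deligne--Lusztig \cite{DL}, and agrees with its $p$-adic analogue by Grosse-Kl\"onne \cite{GK}. For smooth projective varieties, individual degrees are treated by Katz--Messing \cite{KM} and torsion by Gabber \cite{Gab}.

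The closest result we know is due to Eteve \cite{Ete}. For groups with connected centre he constructs a generic category which specializes, for each $\ell$, to the derived category of the unipotent $\ell$-blocks of $\bG^F$, compatibly with Deligne--Lusztig induction. His construction is uniform in $q$, which ours is not. It describes the unipotent blocks up to an equivalence of categories for each $\ell$. Theorem \ref{main} produces complexes of actual representations, in all blocks, and includes the affine case.

Scholze \cite{Sch} uses motives to prove that the $L$-parameters of Fargues--Scholze are independent of $\ell$. His construction is linear over the category of all motives over $k$, and he shows that its Tate part has realizations over $\Z[1/p]$. Our gluing is a twisted version of these realizations. In case (A) we rely on He's reduction to classical varieties \cite{He}. What has to be added is control of the boundary maps in this reduction.

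\subsection{Examples}
For $\bG=\mathrm U_3$ over $\mathbf F_p$, one of the varieties in (C) is open in the Fermat curve of degree $p+1$. The cuspidal unipotent representation $\rho$ is the first cohomology of this curve, and $L_\rho$ has weight one. This example alone forces the condition on $K$.

Case (A) contains the varieties $X_w(b)$ in the affine flag variety and the varieties $X_\mu(b)$ and $X_{\le\mu}(b)$ in the affine Grassmannian. By \cite[\S3]{Zhu}, Corollary \ref{maincor} therefore applies to the reduced special fibres of unramified Rapoport--Zink spaces.

\subsection{Further directions}
Our forms depend on trivializations of the \'etale realizations of the $L_\rho$. We make no claim about compatibility with products.

\begin{question}
Can the $\Lambda$-forms be chosen compatibly with the transitivity of Deligne--Lusztig induction?
\end{question}

\section{Recollections}

This section collects the properties of motives that we need and fixes the meaning of equivariant cohomology complexes.

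\begin{convention}
A \emph{variety} is a separated $k$-scheme of finite type or the perfection of one. Affine bundles and flag bundles are understood up to perfection. We put $\Z'=\Z[1/p]$ and $\Zh=\prod_{\ell\ne p}\Z_\ell$, a faithfully flat $\Z'$-algebra. Extensions of scalars without a subscript are taken over $\Z$, and $\widehat R=R\otimes\Zh$. The letter $E$ denotes a subfield of $\Qb$. Derived categories are stable $\infty$-categories.
\end{convention}

\subsection{Motives}\label{motives}
For a flat $\Z'$-algebra $R$, let $\DM(R)$ be the compactly generated category of \'etale motives over $k$ with coefficients in $R$ \cite{Ayo,CD}. For a variety $f\colon X\to\operatorname{Spec}k$ we put $M(X)=f_!\Z'$. A \emph{twist} of a motive $S$ is an object $S(a)[b]$. A motive is \emph{Tate} if it lies in the localizing subcategory generated by the twists of the unit $\one$. We use the following facts.

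\begin{enumerate}[label=(M\arabic*),wide]
\item The motive $M(X)$ is compact, covariant for open immersions, and invariant under universal homeomorphisms (see also \cite{EK}). It satisfies localization and the K\"unneth formula. An $\A^n$-bundle over $X$ has motive $M(X)(-n)[-2n]$. The rational motive of the quotient by a free action of a finite group is the invariant part. Compact objects of $\DM(E)$ are dualizable.

\item By rigidity, $M\mapsto\lim_n M/n$ sends compact objects of $\DM(\Z')$ to $\D(\Zh)$. Extending by colimits and scalars gives $\omega\colon\DM(R)\to\D(\widehat R)$. Its direct factor $\omega_\ell$ is the monoidal $\ell$-adic realization, and $\omega_\ell M(X)=\RG(X,\Z_\ell)$. We have $\omega=\prod_\ell\omega_\ell$ on compact objects of $\DM(\Z')$. This remains true for $R=\mathcal O_E[1/pN]$ with $E$ a number field, because inverting $N$ changes only finitely many factors.

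\item Compact objects of $\DM(E)$ carry a weight structure whose heart consists of the Chow motives \cite{Bon}. For smooth $X$, the motive $f_!E$ has weights $\le0$ and $f_*E$ has weights $\ge0$. Hence $f_!E\to f_*E$ factors through a Chow motive.

\item Any finite collection of compact motives and morphisms descends to a finite field $\mathbf F_Q$. A Chow motive then has a Frobenius endomorphism. Its eigenvalues in degree $d$ of an $\ell$-adic or the crystalline realization have complex absolute values $Q^{d/2}$ \cite{Del,KM}.

\item By Quillen's computation of the $K$-theory of finite fields, $\Hom(\one,\one(a)[b])$ in $\DM(E)$ is $E$ for $a=b=0$ and vanishes otherwise. Consequently the reduction functor of Eberhardt--Scholbach identifies Tate motives in $\DM(E)$ with graded complexes of $E$-vector spaces \cite[Proposition 5.3]{ES}. In particular, every Tate motive in $\DM(E)$ is a direct sum of twists of $\one$.
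\end{enumerate}

A motive $M\in\DM(E)$ is a summand of $M\otimes_E\Qb$. So $M$ is Tate as soon as its extension to $\Qb$ is.

\subsection{Smooth actions}
Let $J$ be a finite group or the group of $\mathsf F$-points of a connected reductive group. If $R$ is a Noetherian $\Z'$-algebra, then submodules of finitely generated smooth $R[J]$-modules are finitely generated \cite{DHKM}.

For a presentable stable $R$-linear category $\mathcal C$, put $\mathcal C^J=\mathcal C\otimes_R\D(J,R)$. Colimit-preserving linear functors on $\mathcal C$, and their natural transformations, extend to $\mathcal C^J$. Every finitely generated projective representation $\Pi$ gives a functor $\Hom_J(\Pi,-)\colon\mathcal C^J\to\mathcal C$. These functors commute with the extensions just mentioned and jointly detect isomorphisms.

\begin{definition}
A \emph{$J$-variety} is a separated $k$-scheme $X$ which is locally a variety, with an action of $J$ such that every quasi-compact open subscheme is fixed pointwise by an open subgroup.
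\end{definition}

Consider the category of varieties and open immersions. A $J$-variety $X$ defines a presheaf of smooth $\Z'[J]$-modules on it, which sends $U$ to the free module on the open immersions $U\to X$. Applying the colimit-preserving linear extension of $M$ to this presheaf yields
\[
M(X)\in\DM(\Z')^J.
\]
Its underlying motive is $\colim_UM(U)$, taken over the quasi-compact open subschemes. The same construction applied to \'etale cohomology defines
\[
\RG(X,\Z_\ell)=\omega_\ell M(X),\qquad \RG(X,\Zh)=\omega M(X).
\]
In particular, $\Hc^i(X,\Z_\ell)=\colim_U\Hc^i(U,\Z_\ell)$, as usual.

Let $P\subset J$ be compact open, let $\tau$ be a finite-dimensional smooth $\Qb$-representation of $P$, and write $\ind$ for compact induction. By construction,
\begin{equation}\label{isotypic}
M(X)_\tau:=\Hom_J(\ind_P^J\tau,M(X)\otimes\Qb)=\colim_U\Hom_P(\tau,M(U)\otimes\Qb),
\end{equation}
where $U$ runs over the $P$-stable quasi-compact open subschemes. On each of them $P$ acts through a finite quotient.

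\subsection{The arithmetic square}
\begin{lemma}\label{square}
Let $\widehat C\in\D(J,\widehat\Lambda)$ and $V\in\D(J,K)$, and let $V\otimes\Zh\cong\widehat C\otimes\Q$ be an isomorphism in $\D(J,\widehat K)$. Then the fibre product $C=V\times_{\widehat C\otimes\Q}\widehat C$ in $\D(J,\Lambda)$ satisfies $C\otimes\Zh\cong\widehat C$, and
\begin{equation}\label{fibre}
H^i(C)=H^i(V)\times_{H^i(\widehat C)\otimes\Q}H^i(\widehat C).
\end{equation}
\end{lemma}

\begin{proof}
We have $C\otimes\Q=V$ and $C/\ell=\widehat C/\ell$ for all $\ell\neq p$. So $C\otimes\Zh\to\widehat C$ is an isomorphism rationally and modulo every prime, hence an isomorphism.

For $v\in H^i(V)$, some multiple $Nv$ comes from $H^i(\widehat C)$, and $\Zh=\Z+N\Zh$. Hence $H^i(V)\oplus H^i(\widehat C)$ surjects onto $H^i(\widehat C)\otimes\Q=H^i(V)\otimes\Zh$. Now \eqref{fibre} follows from the Mayer--Vietoris sequence.
\end{proof}

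\section{Twisted Tate motives}

Here we study tensor products of Tate motives with a fixed invertible motive. We show how to recognize them, how to shrink their coefficient field, and how to obtain integral forms from them.

\subsection{Lines and reduction}
\begin{deflem}\label{line}
A \emph{line} is a $\otimes$-invertible Chow motive $L\in\DM(E)$. All its $\ell$-adic realizations and its crystalline realization are concentrated in the same degree $d$. If $E$ is a number field, then $\omega(L)\cong\widehat E[-d]$.

We call $L$ \emph{supersingular} if its Frobenius endomorphism over $\mathbf F_Q$ is a root of unity times $Q^{d/2}$.
\end{deflem}

\begin{proof}
We may assume that $E$ is a number field. The Frobenius is a scalar $\alpha\in\End(L)=E$. At each finite place of $E$ the realization is invertible, so it lies in a single degree $d$. By (M4), this degree is determined by $|\alpha|=Q^{d/2}$.

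The motive $L$ extends to an invertible object $L'$ of $\DM(R)$ for some $R=\mathcal O_E[1/pN]$. Each $R\otimes\Z_\ell$ is a finite product of fields and discrete valuation rings. Therefore $\omega_\ell(L')\cong(R\otimes\Z_\ell)[-d]$. Taking the product over $\ell$ gives $\omega(L')\cong\widehat R[-d]$ by (M2).
\end{proof}

We say that $M$ is \emph{$L$-Tate} if $M\otimes L^\vee$ is Tate. Such motives form a localizing subcategory. By (M5), they are the direct sums of twists of $L$.

For a line $L$ of degree $d$ over a number field $E$, define
\[
\red_L\colon\DM(E)\to\D(E),\qquad \red_L(M)=\bigoplus_{a\in\Z}\RHom(L(a),M)[-d].
\]
This functor preserves colimits. For $L$-Tate $M$, it is the total complex of the reduction of $M\otimes L^\vee[-d]$. Fix a generator of $\Zh(1)$ and an isomorphism $\omega(L)\cong\widehat E[-d]$. Applying $\omega$ to the evaluation map $\bigoplus_a\RHom(L(a),M)\otimes_EL(a)\to M$ gives a natural transformation
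\begin{equation}\label{comparison}
\red_L(M)\otimes\Zh\longrightarrow\omega(M).
\end{equation}
By (M5), it is an isomorphism if $M$ is $L$-Tate.

\subsection{A recognition criterion}
\begin{proposition}\label{criterion}
Let $A,B\in\DM(E)$ be compact, and suppose that $A\otimes B$ is Tate and non-zero. Then $A$ has a summand $S$ with the following properties.
\begin{enumerate}
\item The algebra $D=\End(S)$ is a central division algebra over $E$, and $S\otimes S^\vee\cong D\otimes_E\one$. If $E$ is a number field, $D$ splits at all finite places not above $p$.
\item Let $A'$ be compact. If $A'\otimes B$ or $A'\otimes A^\vee$ is Tate, then $A'$ is a finite sum of twists of $S$.
\end{enumerate}
In particular, $S$ is invertible if $D=E$, which is automatic for $E=\Qb$.
\end{proposition}

\begin{proof}
By (M5), the coevaluation $\one\to(A\otimes B)\otimes(A\otimes B)^\vee$ is split injective. It factors through $B\otimes B^\vee$, which therefore has $\one$ as a summand. Hence $A'\otimes A^\vee$ is a summand of $(A'\otimes B)\otimes(A\otimes B)^\vee$, and the first hypothesis in (2) implies the second. In particular $A\otimes A^\vee$ is Tate. So $\End(A)$ is finite-dimensional, and $A$ has a summand $S\ne0$ with local endomorphism ring.

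Consider the finite-dimensional $\Z^2$-graded algebra
\[
\mathcal E=\bigoplus_{a,b}\Hom(S,S(a)[b]).
\]
Choose $\lambda\colon E\to\Qb_\ell$ with $\ell\ne p$. Put $E_\lambda=\lambda(E)\Q_\ell$, and let $H$ be the total cohomology of the $E_\lambda$-linear realization of $S$. Since $S\otimes S^\vee$ is Tate, realization induces an isomorphism $\mathcal E\otimes_EE_\lambda\cong\End_{E_\lambda}(H)$. Thus $\mathcal E$ is central simple and splits over $E_\lambda$.

A homogeneous element $x$ of degree $\gamma\neq0$ is nilpotent. So for $y$ of degree $-\gamma$, the product $xy$ is not a unit, and it lies in the maximal ideal $\mathfrak m$ of $\mathcal E^0=\End(S)$. It follows that $\mathfrak m\oplus\bigoplus_{\gamma\ne0}\mathcal E^\gamma$ is a proper two-sided ideal, hence zero. Thus $\mathcal E=\mathcal E^0$ is a division algebra, which proves (1).

For (2), the motive $A'\otimes S^\vee$ is Tate. By (1), $A'$ is a summand of $(A'\otimes S^\vee)\otimes S$, a finite sum of twists of $S$. We conclude by the Krull--Schmidt theorem.
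\end{proof}

\subsection{Descent of coefficients}
Let $\mathcal L$ be the set of supersingular lines over $\Qb$, taken up to isomorphism and twist. The group $\Gal(\Qb/\Q)$ acts on $\mathcal L$ with open stabilizers. The local computation in the next proof is the one familiar from motives over finite fields, see \cite{Mil}. We need no conjecture on algebraic cycles, because Proposition \ref{criterion} supplies the endomorphisms.

\begin{proposition}\label{descent}
Let $E$ be a number field which splits $B_{p,\infty}$. Every class $c\in\mathcal L$ fixed by $\Gal(\Qb/E)$ is represented by a line over $E$.
\end{proposition}

\begin{proof}
Represent $c$ by a line over a finite extension of $E$, and let $A\in\DM(E)$ be its restriction of scalars. This is a Chow motive, and $A\otimes_E\Qb$ is a sum of lines of class $c$. Hence $A\otimes A^\vee$ is Tate. Apply Proposition \ref{criterion} with $B=A^\vee$ to obtain $S$ and $D$, and write $\dim_ED=m^2$. Since $S\otimes S^\vee\cong\one^{m^2}$, we have $S\otimes_E\Qb\cong L^m$ for a single line $L$ of class $c$, say of degree $d$. It remains to see that $m=1$.

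Let $v$ be a place above $p$, and let $H_v$ be the $v$-component of the crystalline realization of $S$. This is an isocrystal over $k$ of dimension $m[E_v:\Q_p]$. As $L$ is supersingular, it is isoclinic of slope $d/2$. By Dieudonn\'e--Manin, its endomorphism algebra is central simple over $\Q_p$, of degree $m[E_v:\Q_p]$ and invariant $d/2\in\Q/\Z$. The centralizer of $E_v$ in this algebra is central simple over $E_v$, of degree $m$ and invariant $[E_v:\Q_p]\,d/2$. This invariant is zero, since the local degree is even. The algebra $D\otimes_EE_v$ maps to the centralizer, and the map is an isomorphism by simplicity and dimension. So $D$ splits at $v$.

The algebra $D$ also splits at the other finite places, and $E$ has no real place. By the Albert--Brauer--Hasse--Noether theorem, $D=E$.
\end{proof}

\subsection{Construction of integral forms}
\begin{definition}
A \emph{system of lines} for $J$ is a family $(e_c)_{c\in\mathcal L}$ of orthogonal idempotents in the centre of $\Rep_{\Qb}(J)$, almost all zero, such that:
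\begin{itemize}
\item $\gamma(e_c)=e_{\gamma c}$ for all $\gamma\in\Gal(\Qb/\Q)$;
\item each factor $e_c\Rep_{\Qb}(J)$ has a set of generators of the form $\ind_P^J\tau$.
\end{itemize}
A $J$-variety $X$ is \emph{adapted} to the system if:
\begin{enumerate}[label=(\alph*)]
\item $\Hom_J(\Pi,M(X)\otimes\Qb)$ is $c$-Tate for all $c$ and all finitely generated projective $\Pi\in e_c\Rep_{\Qb}(J)$;
\item $e=\sum_ce_c$ acts as the identity on $\Hc^*(X,\Zh)\otimes\Qb$.
\end{enumerate}
\end{definition}

It suffices to check (a) on generators $\ind_P^J\tau$, where \eqref{isotypic} applies.

For the rest of this section we fix a system of lines and assume that $K$ splits $B_{p,\infty}$. Let $c$ run over representatives of the $\Gal(\Qb/K)$-orbits with $e_c\ne0$. Let $E_c\supset K$ be the fixed field of the stabilizer of $c$. Then $e_c$ is defined over $E_c$. By Proposition \ref{descent} we can fix a line $L_c$ over $E_c$ of class $c$, say of degree $d_c$, and a trivialization of $\omega(L_c)$.

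\begin{proposition}\label{form}
For every adapted $J$-variety $X$ there is a complex $C(X)\in\D(J,\Lambda)$ with $C(X)\otimes\Zh\cong\RG(X,\Zh)\otimes\Lambda$.
\end{proposition}

\begin{proof}
Put $M_c=e_c(M(X)\otimes E_c)\in\DM(E_c)^J$ and
\[
V=\bigoplus_c\red_{L_c}(M_c)\in\D(J,K).
\]
The map \eqref{comparison} for $M_c$ is an isomorphism. Indeed, this can be tested after applying $\Hom_J(\Pi,-)$ for finitely generated projective $\Pi\in e_c\Rep_{E_c}(J)$, and $\Hom_J(\Pi,M_c)$ is $L_c$-Tate by (a). With $W=\RG(X,\Zh)\otimes K$ we obtain
\[
V\otimes\Zh\cong\bigoplus_ce_c(W\otimes_KE_c).
\]
The natural map from $W$ to the right hand side becomes the projection onto $e(W\otimes_K\Qb)$ after applying $-\otimes_K\Qb$. By (b), it is an isomorphism. We conclude by Lemma \ref{square}.
\end{proof}

We call $X$ \emph{good} if it is adapted and $H^*(C(X))$ is finitely generated over $\Lambda[J]$. In this case $C(X)$ is a $\Lambda$-form. By faithful flatness, an adapted $X$ is good if and only if $\Hc^*(X,\Zh)$ is finitely generated over $\Zh[J]$.

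\begin{lemma}\label{devissage}
Let $X$ be a finite-dimensional $J$-variety.
\begin{enumerate}
\item Let $X'\subset X$ be open and $J$-stable. If two of $X'$, $X$, $X\setminus X'$ are good, then so is the third.
\item Let $\widetilde X\to X$ be an equivariant $\A^1$-bundle of $J$-varieties. If $X$ is good, then so is $\widetilde X$.
\item Let $\pi\colon\widetilde X\to X$ be a map of $J$-varieties which is the flag bundle of an equivariant torsor under a connected reductive group. If $\widetilde X$ is good, then so is $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For adapted $X$, the first factor in \eqref{fibre} is
\[
H^i(V)=\bigoplus_{c,a}e_c\colim_U\Hom\bigl(L_c(a),(M(U)\otimes E_c)[i-d_c]\bigr).
\]
Hence maps between twists of the motives $M(U)$ induce $J$-linear maps on the groups $H^*(C(-))$, provided that they are compatible with $J$ and with enlarging $U$.

(1) Adaptedness follows from localization and \eqref{isotypic}. The localization triangles then give a long sequence relating the three groups $H^*(C(-))$. It is exact, because it becomes the \'etale localization sequence after tensoring with $\Zh$. Finite generation follows from the Noetherian property.

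(2) This follows in the same way from (M1).

(3) Choose an equivariant line bundle which is ample on the fibres. Multiplication by the top power of its Chern class, followed by the trace, gives compatible maps $M(\pi^{-1}U)\to M(U)$. Their composite with $\pi^*$ is a fixed integer $N\ne0$. Thus $M(X)_\tau$ is a retract of $M(\widetilde X)_\tau$, and likewise for rational cohomology. So $X$ is adapted, and $H^*(C(X))[1/N]$ is finitely generated.

Now fix $\ell\ne p$. As the structure group is connected, the Leray spectral sequence has the form
\[
E_2^{ab}=\Hc^a(X,\Z_\ell)^{\oplus r_b}\Longrightarrow\Hc^{a+b}(\widetilde X,\Z_\ell),\qquad r_0=1.
\]
The kernel of $E_2^{a0}\to\Hc^a(\widetilde X,\Z_\ell)$ is filtered by subquotients of terms with smaller $a$. By induction on $a$, each $\Hc^a(X,\Z_\ell)$ is finitely generated over $\Z_\ell[J]$. We conclude because $\Z'[1/N]\times\prod_{\ell\mid N,\,\ell\ne p}\Z_\ell$ is faithfully flat over $\Z'$.
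\end{proof}

\section{Classical Deligne--Lusztig varieties}

We now construct the lines $L_\rho$ and prove Theorem \ref{main} in case (C).

Fix an $F$-stable Borel subgroup $\bT\bU\subset\bG$ with $F$-stable maximal torus $\bT$, and let $\mathbf N$ be the normalizer of $\bT$. For $a,a'\in\bG/\bU$ and $m\in\mathbf N$, write $a\xrightarrow{m}a'$ if $(a,a')$ lies in the $\bG$-orbit of $(\bU,m\bU)$. By the Bruhat decomposition, every pair determines a unique $m$. Up to $\bG^F$-equivariant isomorphism, the varieties $Y_\bV$ with $\bL$ a torus are the smooth varieties
\[
Y(n)=\{a\in\bG/\bU\mid a\xrightarrow{n}F(a)\},\qquad n\in\mathbf N.
\]
We use two known facts about their $\Qb_\ell$-cohomology, for one fixed $\ell$.
\begin{enumerate}[label=(D\arabic*),wide]
\item Every irreducible representation $\rho$ of $\bG^F$ occurs in the image of $\Hc^*(Y(n))\to H^*(Y(n))$ for some $n$. Indeed, $\rho$ occurs in some $\Hc^*(Y(n))$ by \cite[Corollary 7.7]{DL}. If the length of $n$ is minimal with this property, the map is an isomorphism on $\rho$-isotypic parts \cite[\S8]{BR}.

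\item For sufficiently divisible $j$, the eigenvalues of $F^j$ on the image of $\Hc^i(Y(n))\to H^i(Y(n))$ are roots of unity times $q^{ij/2}$. Lusztig proves this for the intersection cohomology, with twisted coefficients, of the closures of Deligne--Lusztig varieties in the flag variety \cite[Chapter 2, 2.18--2.20]{Lus84}. The image is a subquotient of a sum of such groups. One may assume here that the centre of $\bG$ is connected, since a regular embedding replaces $Y(n)$ by a disjoint union of copies of itself.
\end{enumerate}

\subsection{Products of two varieties}
The following argument combines the stratification behind the orthogonality relations \cite[\S6]{DL} with Deodhar's decomposition \cite{Deo}.

For a simple reflection $s$ with root $\alpha$, let $u_{\pm\alpha}$ and $\dot s$ be the images of the standard root homomorphisms and of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ under a root map $\mathrm{SL}_2\to\bG$. Let $\mathbf D$ be a torus. We call $\mu\colon\mathbf D\to\mathbf N$ \emph{monomial} if it is a translate of a homomorphism $\mathbf D\to\bT$. For simple reflections $s_1,\dots,s_r$, put
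\[
\mathcal Q(s_1,\dots,s_r;\mu)=\{(t,a_0,\dots,a_r)\mid t\in\mathbf D,\ \bU=a_0\xrightarrow{\dot s_1}\cdots\xrightarrow{\dot s_r}a_r=\mu(t)\bU\}.
\]

\begin{lemma}\label{gallery}
If $\mu$ is monomial, the motive of $\mathcal Q(s_1,\dots,s_r;\mu)$ is Tate.
\end{lemma}

\begin{proof}
For $r=0$ the variety is $\mu^{-1}(1)$. With its reduced structure it is empty or a finite disjoint union of tori.

Let $r>0$. Put $s=s_r$ and $\mathbf s'=(s_1,\dots,s_{r-1})$, and let $y$ be the image of $\mu$ in the Weyl group. The last arrow says that
\[
a_{r-1}=\mu(t)u_\alpha(z)\dot s^{-1}\bU\qquad\text{for a unique }z\in\A^1.
\]
If $y\alpha>0$, then $u=\mu(t)u_\alpha(z)\mu(t)^{-1}$ lies in $\bU$. Translating $a_0,\dots,a_{r-1}$ by $u^{-1}$ identifies the variety with $\A^1\times\mathcal Q(\mathbf s';\mu\dot s^{-1})$.

If $y\alpha<0$, the locus $z=0$ is $\mathcal Q(\mathbf s';\mu\dot s^{-1})$. For $z\ne0$, a computation in $\mathrm{SL}_2$ gives
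\[
u_\alpha(z)\dot s^{-1}\bU=u_{-\alpha}(z^{-1})\alpha^\vee(z)\bU.
\]
Now $u=\mu(t)u_{-\alpha}(z^{-1})\mu(t)^{-1}$ lies in $\bU$. Translating by $u^{-1}$ identifies the locus $z\ne0$ with $\mathcal Q(\mathbf s';\mu')$, where $\mu'(t,z)=\mu(t)\alpha^\vee(z)$ is monomial on $\mathbf D\times\bG_{\mathrm m}$. The lemma follows by induction.
\end{proof}

\begin{proposition}\label{product}
For $n,n'\in\mathbf N$, the motive $\bigl(M(Y(n)\times Y(n'))\otimes\Q\bigr)^{\bG^F}$ is Tate.
\end{proposition}

\begin{proof}
Stratify the product by the coset $x\in\mathbf N/\bT$ which contains the relative position of $(a,a')$. By localization, it suffices to treat one stratum $Z_x$. The variety
\[
\widehat Z_x=\{(g,m)\in\bG\times x\mid(g\bU,gm\bU)\in Z_x\}
\]
is a $\bG^F$-equivariant torsor over $Z_x$ under the connected unipotent group $\bU\cap{}^x\bU$. By (M1), it is enough to show that $\bG^F\backslash\widehat Z_x$ has a Tate motive. The Lang map $h=g^{-1}F(g)$ identifies this quotient with
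\[
\{(h,m)\in\bG\times x\mid\bU\xrightarrow{n}h\bU,\ \ m\bU\xrightarrow{n'}hF(m)\bU\}.
\]
Via $(h,m)\mapsto(m,h\bU,hF(m)\bU)$, this is a torsor under $\bU\cap{}^{F(x)}\bU$ over
\[
\mathcal Q=\{(m,a,a')\mid m\in x,\ \ \bU\xrightarrow{n}a\xrightarrow{F(m)}a'\xrightarrow{n'^{-1}}m\bU\}.
\]
Let $(s_1,\dots,s_r)$ be the concatenation of reduced words for $n$, $F(x)$ and $n'^{-1}$. Write $nF(m)n'^{-1}=\dot s_1\cdots\dot s_r\,\nu(m)$ with $\nu(m)\in\bT$. An arrow factors uniquely along a reduced word. Moreover, $a\xrightarrow{m}a'$ implies $at\xrightarrow{t^{-1}mt'}a't'$ for $t,t'\in\bT$, so all torus factors can be moved to the last vertex. This gives
\[
\mathcal Q\cong\mathcal Q(s_1,\dots,s_r;\mu),\qquad\mu(m)=m\,\nu(m)^{-1}.
\]
After identifying the coset $x$ with $\bT$, the map $\mu$ is monomial. So Lemma \ref{gallery} applies.
\end{proof}

\subsection{The line attached to a representation}
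\begin{theorem}\label{lines}
For each irreducible $\Qb$-representation $\rho$ of $\bG^F$ there is a unique class $[L_\rho]\in\mathcal L$ such that $M(Y(n))_\rho$ is $L_\rho$-Tate for all $n$. The map $\rho\mapsto[L_\rho]$ is $\Gal(\Qb/\Q)$-equivariant.
\end{theorem}

\begin{proof}
By the K\"unneth formula and Proposition \ref{product}, the motive $M(Y(n))_\rho\otimes M(Y(n'))_{\rho^*}$ is Tate for all $n,n'$. Choose $n$ as in (D1), let $\delta=\dim Y(n)$, and put
\[
A=M(Y(n))_\rho,\qquad B=M(Y(n))_{\rho^*},\qquad A'=B^\vee(-\delta)[-2\delta].
\]
By Poincar\'e duality, $A'$ is the $\rho$-part of $f_*\Qb$, where $f$ is the structural map of $Y(n)$. The natural map $A\to A'$ has non-zero realization. In particular $A\otimes B\ne0$.

Proposition \ref{criterion} gives an invertible motive $S$ such that $A'$ and all $M(Y(n'))_\rho$ are sums of twists of $S$. By (M5), some matrix entry of $A\to A'$ is an isomorphism. So the identity of some twist $L_\rho$ of $S$ factors through $A\to A'$. By (M3), $L_\rho$ is a Chow motive. The factorization is defined over a finite field, so the Frobenius of $L_\rho$ is among the eigenvalues in (D2). Hence $L_\rho$ is supersingular.

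Uniqueness holds because $A\ne0$. It implies equivariance, since the motives $M(Y(n))$ have coefficients in $\Z'$.
\end{proof}

\begin{corollary}\label{levi}
Let $\bL$ and $\bV$ be as in {\rm(C)}, and let $\eta$ be an irreducible representation of $\bL^F$.
\begin{enumerate}
\item The motive $M(Y_\bV)_{\rho\boxtimes\eta^*}$ is $(L_\rho\otimes L_\eta^\vee)$-Tate.
\item If $\bV$ is $F$-stable and $\eta$ occurs in $\rho^{\bV^F}$, then $[L_\rho]=[L_\eta]$.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose a variety $Y'=Y(n)$ for the group $\bL$ with $M(Y')_\eta\ne0$. By transitivity of Deligne--Lusztig varieties \cite{Lus76a}, the quotient $(Y_\bV\times Y')/\bL^F$ is isomorphic to some $Y(n')$ for $\bG$. Hence $M(Y_\bV)_{\rho\boxtimes\eta^*}\otimes M(Y')_\eta$ is a summand of an $L_\rho$-Tate motive. As $M(Y')_\eta$ has a twist of $L_\eta$ as a summand, this proves (1).

In (2), $Y_\bV$ is the finite set $\bG^F/\bV^F$. So the motive in (1) is a non-zero sum of copies of $\one$.
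\end{proof}

\subsection{Integral forms and their coefficient ring}
\begin{theorem}\label{classical}
Suppose that $K$ splits $B_{p,\infty}$, and let $(X,J)$ be as in {\rm(C)}. Then $\Hc^*(X,\Zh)$ is finitely generated over $\Zh$, and the cohomology of $X$ has a $\Lambda$-form.
\end{theorem}

\begin{proof}
Let $e_c$ be the sum of the central idempotents of those $\rho\boxtimes\eta^*$ with $[L_\rho\otimes L_\eta^\vee]=c$. This is a system of lines with $\sum e_c=1$. By Corollary \ref{levi}, $Y_\bV$ is adapted to it. So is $Y_\bV/\bL^F$, whose rational motive is a summand of that of $Y_\bV$.

For a suitable number field $E$, the motive $M(X)\otimes E$ is a finite sum of invertible objects. This decomposition extends over some $\mathcal O_E[1/pN]$. So $\Hc^*(X,\Z_\ell)$ is free of constant rank for $\ell\nmid pN$, and the product over all $\ell\ne p$ is finitely generated over $\Zh$. Hence $X$ is good.
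\end{proof}

\begin{remark}
Fact (D2) and Proposition \ref{descent} serve only to control $K$. Without them, the proofs of Theorems \ref{classical} and \ref{affine} work for any number field over which the finitely many lines and idempotents are defined. This suffices for Corollary \ref{maincor}.
\end{remark}

The converse rests on the Schur indices of the cuspidal unipotent character of $\mathrm U_3$. These are known, see \cite{Ohm}, and we include the short argument.

\begin{proposition}\label{sharp}
Let $X$ be the one-dimensional Deligne--Lusztig variety in the flag variety of $\bG=\mathrm U_3$ over $\mathbf F_p$. If its cohomology has a $\Lambda$-form, then $K$ splits $B_{p,\infty}$.
\end{proposition}

\begin{proof}
The curve $X$ is open in the supersingular Fermat curve $\overline X$ of degree $p+1$. The representation $\rho=H^1(\overline X,\Q_\ell)$ of $\bG^F$ is absolutely irreducible and occurs exactly once in $\Hc^1(X,\Q_\ell)$ \cite{Lus76b}. Its character has integer values, and it is the same for every $\ell\ne p$ and for crystalline cohomology.

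Let $D$ be the corresponding central simple factor of $\Q[\bG^F]$. It splits at every $\ell\ne p$. By dimension, $D\otimes\Q_p$ is the full endomorphism algebra of the isocrystal $H^1_{\mathrm{cris}}(\overline X)[1/p]$, which has slope $1/2$. By reciprocity, $D$ is Brauer equivalent to $B_{p,\infty}$. A $\Lambda$-form $C$ yields the $K[\bG^F]$-module $H^1(C)\otimes\Q$, in which $\rho$ has multiplicity one. Hence $K$ splits $D$.
\end{proof}

\section{Affine Deligne--Lusztig varieties}

Finally, we treat case (A). Here $J$ is the group of $\mathsf F$-points of a connected reductive group. We regard $X_\Sigma(b)$ as a perfect scheme. It is finite-dimensional and locally perfectly of finite type \cite{HV}. A quasi-compact subset is bounded in the affine flag variety, so an open subgroup of $J$ fixes it pointwise. Thus $X_\Sigma(b)$ is a $J$-variety.

\subsection{Lines for representations of depth zero}
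Let $P\subset J$ be a parahoric subgroup with pro-unipotent radical $P^+$. Then $P/P^+$ is a finite reductive group. Each of its irreducible $\Qb$-representations $\tau$ has a class $[L_\tau]\in\mathcal L$ by Theorem \ref{lines}. Put $\Pi_\tau=\ind_P^J\tau$. We recall two facts from \cite{MP,Mor}.
\begin{enumerate}[label=(P\arabic*),wide]
\item Up to isomorphism there are finitely many $\Pi_\tau$. They are projective generators of a direct factor of $\Rep_{\Qb}(J)$, the representations of depth zero.

\item For parahoric subgroups $P,P'$, the image of $P\cap P'$ in $P/P^+$ is a parabolic subgroup, whose unipotent radical is the image of $P\cap P'^+$. The same holds with $P$ and $P'$ exchanged. The resulting identification of the two Levi quotients comes from an isomorphism of algebraic groups over the residue field.
\end{enumerate}

\begin{lemma}\label{orthogonal}
If $\Hom_J(\Pi_\tau,\Pi_{\tau'})\ne0$, then $[L_\tau]=[L_{\tau'}]$. Consequently, there is a system of lines for $J$ such that $e_c\Rep_{\Qb}(J)$ is generated by the $\Pi_\tau$ with $[L_\tau]=c$, and $\sum_ce_c$ is the projector onto depth zero.
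\end{lemma}

\begin{proof}
By Mackey's formula, after conjugating $(P',\tau')$ there is a non-zero $(P\cap P')$-linear map $\tau\to\tau'$. It factors through the coinvariants of $P\cap P'^+$, and it lands in the invariants of $P^+\cap P'$. By (P2), the Harish-Chandra restrictions of $\tau$ and $\tau'$ to the common Levi quotient share a constituent $\eta$. Corollary \ref{levi}(2) gives $[L_\tau]=[L_\eta]=[L_{\tau'}]$.

The endomorphism algebra of the progenerator $\bigoplus_\tau\Pi_\tau$ from (P1) is therefore a product indexed by the classes $c$. This defines the $e_c$. They are Galois equivariant by Theorem \ref{lines}.
\end{proof}

\subsection{Reduction to classical varieties}
Fix a $\sigma$-stable Iwahori subgroup $\mathcal I\subset\mathcal K$. For $w$ in the Iwahori--Weyl group, let $X_w(b)$ be the variety attached to $\mathcal I$ and $\Sigma=\mathcal Iw\mathcal I$. We use the following results, in which all maps are $J$-equivariant maps of perfect schemes. See \cite{HZZ} for an account that includes mixed characteristic.
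\begin{enumerate}[label=(H\arabic*),wide]
\item Suppose that $w$ has minimal length in its $\sigma$-conjugacy class. Then $X_w(b)$ is empty or isomorphic to $J\times^{P'}X_0$. Here $P'\subset J$ is parahoric, and $X_0$ is a Deligne--Lusztig variety in the flag variety of its reductive quotient \cite[Theorem 4.8]{He}. (There $X_0$ is attached to a parahoric subgroup of $G(\breve{\mathsf F})$ which meets $J$ in $P'$. The roots of its reductive quotient vanish on the Newton point, so the two reductive quotients agree.)

\item Otherwise there are $w',w''$ of smaller length such that $X_w(b)$ is the disjoint union of a closed and an open $J$-stable part of the following form. The first is an $\A^1$-bundle over $X_{w'}(b)$. The second is the complement of a section in an $\A^1$-bundle over $X_{w''}(b)$. This combines the theorem of He--Nie on minimal length elements \cite{HN} with the Deligne--Lusztig reduction \cite[\S2.5]{GH}.
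\end{enumerate}

\begin{theorem}\label{affine}
Suppose that $K$ splits $B_{p,\infty}$. Then $X_\Sigma(b)$ is good for the system of lines in Lemma \ref{orthogonal}. In particular, its cohomology has a $\Lambda$-form.
\end{theorem}

\begin{proof}
First let $X=J\times^{P'}X_0$ be as in (H1). By \eqref{isotypic} and Mackey's formula,
\[
M(X)_\tau\cong\bigoplus_{\tau'}\Hom_J(\Pi_\tau,\Pi_{\tau'})\otimes_{\Qb}M(X_0)_{\tau'},
\]
where $\tau'$ runs over the irreducible representations of $P'/P'^+$. The variety $X_0$ is the quotient of some $Y(n)$ by a finite torus. So $M(X_0)_{\tau'}$ is $L_{\tau'}$-Tate by Theorem \ref{lines}. By Lemma \ref{orthogonal}, the sum is $L_\tau$-Tate, which is condition (a). Next,
\[
\Hc^*(X,\Zh)=\ind_{P'}^J\Hc^*(X_0,\Zh).
\]
After tensoring with $\Qb$ this is a sum of representations $\Pi_{\tau'}$, which gives (b). It is finitely generated by Theorem \ref{classical}. Hence $X$ is good.

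By (H2), Lemma \ref{devissage}(1),(2) and induction on the length, every $X_w(b)$ is good. The preimage of $X_\Sigma(b)$ in $G(\breve{\mathsf F})/\mathcal I$ is stratified by the finitely many $X_w(b)$ with $\mathcal Iw\mathcal I\subset\Sigma$, so it is good as well. This preimage is the flag bundle of a $J$-equivariant torsor on $X_\Sigma(b)$ under the reductive quotient of $\mathcal K$. We conclude by Lemma \ref{devissage}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Take $K=\Q(\sqrt{-p})\subset\mathbf C$ and a $\Lambda$-form $C$. By flatness,
\[
H^i(C)\otimes\Z_\ell\cong\Hc^i(X,\Z_\ell)\otimes\Lambda.
\]
Extend scalars along the map $\Lambda\otimes\Z_\ell\to\mathbf C$ given by the inclusion of $\Lambda$ and by $\iota$. This identifies $\Hc^i(X,\Q_\ell)\otimes_\iota\mathbf C$ with $H^i(C)\otimes_\Lambda\mathbf C$, which proves (1).

The torsion submodule of $H^*(C)$ is finitely generated over $\Lambda[J]$ by the Noetherian property. So it is killed by some $N\geq1$. The quotient of $H^*(C)$ by this submodule stays torsion-free after tensoring with $\Z_\ell$. This proves (2).
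\end{proof}

\end{document}
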